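\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ux}{\underline{x}}
\newcommand{\uxi}{\underline{\xi}}
\newcommand{\wave}{e^{it\sqrt{-\Delta}}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[The square function conjecture for the cone]{A weighted approach to the square function conjecture for the cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{42B15, 42B25}
\keywords{Square function conjecture, local smoothing, decoupling, Nikodym maximal function}

\begin{abstract}
Square function estimates for the light cone have served for over thirty years as a route to local smoothing for the wave equation. We show that this route can be reversed: in every dimension, local smoothing in $L^p$ with an arbitrarily small loss implies the reverse square function estimate in $L^p$. Combined with the local smoothing theorem recently announced by OpenAI, this proves the square function conjecture for the cone in $\R^{n+1}$ in the full range $2\le p\le \frac{2n}{n-1}$, for all $n$. The case $n=2$ is the theorem of Guth, Wang and Zhang. We also obtain a two-sided Littlewood--Paley theorem for the cone.
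\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our aim is to prove the reverse square function estimate for the light cone in all dimensions. Much of the progress on the restriction and Kakeya problems has come from learning to move between different formulations of them, as Tao, Vargas and Vega \cite{tvv} did between linear and bilinear estimates. In the resulting hierarchy, local smoothing for the wave equation implies the Bochner--Riesz, restriction and Kakeya conjectures (see \cite{tao}). The square function estimate has been regarded as a still stronger statement, from which local smoothing might be derived \cite{mss}. Local smoothing has now been announced in every dimension by OpenAI \cite{openai}, and we show that the square function estimate follows from it.

We use the decoupling theorem of Bourgain and Demeter \cite{bd}, refinements of it in the spirit of \cite{giow,ciw}, and Rubio de Francia's construction of weights \cite{rdf}. We also work with a very short piece of the cone, a device from \cite{bd,gwz} which goes back to \cite{ps}. The new ingredient is a weighted inequality (Theorem \ref{dual}), which allows the fine structure of a weight to be discarded.

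Section \ref{sq} states the conjecture, the earlier results and the main theorem. In Section \ref{nik} we extract from local smoothing a multiplier estimate and a Nikodym estimate. Section \ref{wt} proves the weighted inequality and then the main theorem. Two applications are given in Section \ref{app}, and some routine facts about weights are kept for an Appendix.

\section{Square function estimates}\label{sq}

Fix $n\ge2$ and put $p_n=\frac{2n}{n-1}$. We write $x=(\ux,t)$ and $\xi=(\uxi,\xi_{n+1})$ for points of $\R^n\times\R$. The \emph{spectrum} of a function is the support of its Fourier transform, and $m(D)$ is the Fourier multiplier with symbol $m$, where $D=-i\nabla$. Implicit constants may depend on $n$, on the exponents, on $\eps$, on fixed cutoff functions, and on the constants called $A,A',\dots$. We write $X\lessapprox Y$ if $X\le C_\eps\delta^{-\eps}Y$ for every $\eps>0$.

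For $A\ge1$, $0<\delta<1$ and $\omega\in S^{n-1}$, define the sector
$$\theta_\omega=\Big\{\xi:\ A^{-1}\le|\uxi|\le A,\ \ \Big|\frac{\uxi}{|\uxi|}-\omega\Big|\le A\delta,\ \ \big|\xi_{n+1}-|\uxi|\big|\le A\delta^2\Big\}.$$
We use $SF(p)$ to denote the statement that
\begin{equation}\label{sf}
\Big\|\sum_{\omega\in\Omega}F_\omega\Big\|_p\lessapprox\Big\|\Big(\sum_{\omega\in\Omega}|F_\omega|^2\Big)^{1/2}\Big\|_p
\end{equation}
for every $A$, every $\delta$-separated set $\Omega\subset S^{n-1}$, and all $F_\omega\in L^p(\R^{n+1})$ with spectrum in $\theta_\omega$. The square function conjecture for the cone is

\begin{conjecture}\label{conj}
$SF(p)$ holds for $2\le p\le p_n$.
\end{conjecture}

The range is best possible; see Section \ref{nec}. The history of the problem is summarized in Table 1. Guth, Wang and Zhang \cite{gwz} settled the case $n=2$, by an argument built on the exponent $p_2=4$ being even. For $n\ge3$ we know of no earlier proof of $SF(p)$ for any $p>2$.

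\begin{table}[ht]
\begin{tabular}{llll}
1.& all $n$ & $SF(2)$ & Plancherel\\
2.& $n=2$ & $p=4$, with loss $\delta^{-1/4}$ & Mockenhaupt, 1993 \cite{mock}\\
3.& $n=2$ & $p=4$, with smaller losses & Bourgain, 1995 \cite{bourgain}; Tao, Vargas, 2000 \cite{tv}\\
4.& $n=2$ & $SF(3)$ & Lee, Vargas, 2012 \cite{lv}\\
5.& $n=2$ & $SF(4)$ & Guth, Wang, Zhang, 2020 \cite{gwz}\\
6.& all $n$ & $SF(p_n)$ & Corollary \ref{full}
\end{tabular}
\medskip
\caption{Square function estimates for the cone in $\R^{n+1}$.}
\end{table}

If the right-hand side of \eqref{sf} is enlarged by exchanging the two norms, one obtains a decoupling inequality, and this is known in a wider range.

\begin{theorem}[{Bourgain, Demeter \cite[Theorem 1.2]{bd}}]\label{bd}
Let $q=\frac{2(n+1)}{n-1}$. If $\Omega$ is $\delta$-separated and each $F_\omega\in L^q$ has spectrum in $\theta_\omega$, then $\|\sum_\omega F_\omega\|_q\lessapprox(\sum_\omega\|F_\omega\|_q^2)^{1/2}$.
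\end{theorem}

We use $LS(p)$ to denote the local smoothing estimate
\begin{equation}\label{ls}
\|\wave\chi(D)f\|_{L^p(\R^n\times[-R,R])}\lesssim R^{\frac1p+\eps}\|f\|_{L^p(\R^n)},
\end{equation}
for all $R\ge1$, $\eps>0$ and $\chi\in C_c^\infty(\R^n\setminus\{0\})$. By interpolation with conservation of energy, $LS(p_0)$ implies $LS(p)$ for $2\le p\le p_0$. The following was conjectured by Sogge \cite{sogge}.

\begin{theorem}[OpenAI \cite{openai}]\label{oa}
For all $n\ge2$ and $\eps>0$,
$$\|\wave f\|_{L^{p_n}(\R^n\times[1,2])}\lesssim\|f\|_{W^{\eps,p_n}(\R^n)}.$$
\end{theorem}

For $n=2$ this was proved in \cite{gwz}; an exposition of the general case is given in \cite{wang}. Rescaling and summing over dyadic intervals of time turns Theorem \ref{oa} into $LS(p_n)$.

Our main result, which will be proved in Section \ref{proof}, is

\begin{theorem}\label{main}
Let $n\ge2$ and $2<p_0<\infty$. If $LS(p_0)$ holds, then $SF(p)$ holds for all $2\le p\le p_0$.
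\end{theorem}

From Theorems \ref{oa} and \ref{main} we obtain

\begin{corollary}\label{full}
Conjecture \ref{conj} is true for every $n\ge2$.
\end{corollary}

The only deep result used in the proof of Theorem \ref{main} is Theorem \ref{bd}. Corollary \ref{full} and Section \ref{app} depend in addition on Theorem \ref{oa}, which comes from a recent preprint and which we use as a black box.

\subsection{Necessity of $p\le p_n$}\label{nec}

We sketch the standard example. Let $A\ge2$ and let $\Omega$ be maximal. Take $\widehat{F_\omega}$ to be a non-negative bump function adapted to the part of $\theta_\omega$ where $||\uxi|-1|\le\delta$, normalized so that $F_\omega(0)=1$. Then $F_\omega$ decays rapidly away from a tube of width $\delta^{-1}$ and length $\delta^{-2}$ around a light ray through the origin. For $\delta^{-1}\le\ell\le\delta^{-2}$, these tubes cover measure $O(\delta^{-1}\ell^n)$ in the region $|x|\sim\ell$, with multiplicity $O((\delta^2\ell)^{1-n})$. If $p>p_n$, the $p$-th power of the right-hand side of \eqref{sf} is therefore $O(\delta^{-(n-1)p/2-n-1})$. On the other hand $|\sum F_\omega|\gtrsim\delta^{1-n}$ when $|\ux|\ll1$ and $|t|\ll\delta^{-1}$. Thus \eqref{sf} would force $(n-1)p/2\le n$.

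\subsection{Lorentz rescaling}\label{lorentz}

Write $\eta=(\xi_1,\dots,\xi_{n-1})$, $a=\xi_{n+1}+\xi_n$ and $b=\xi_{n+1}-\xi_n$. On the half-space $a>0$ we use the coordinates $(v,a,h)$, where
$$v=\frac\eta a,\qquad h=\frac{ab-|\eta|^2}{a^2}=\frac{\xi_{n+1}^2-|\uxi|^2}{a^2}.$$
The forward cone is $\{h=0\}$. For $w\in\R^{n-1}$ and $0<\sigma\le1$ put
$$\Gamma^A(w,\sigma)=\{|v-w|\le A\sigma,\ \ A^{-1}\le a\le A,\ \ |h|\le A\sigma^2\}.$$
Let $w(\omega)=(\omega_1,\dots,\omega_{n-1})/(1+\omega_n)$. When $w(\omega)$ is bounded and $\delta$ is small, each of $\theta_\omega$ and $\Gamma^A(w(\omega),\delta)$ is contained in the other once $A$ is enlarged. So $SF(p)$ and Theorem \ref{bd} may be read with either kind of sector.

The linear map
$$L_{w,\sigma}(\eta,a,b)=(\sigma\eta+aw,\ a,\ \sigma^2b+2\sigma w\cdot\eta+a|w|^2)$$
sends $(v,a,h)$ to $(w+\sigma v,a,\sigma^2h)$. Hence it maps $\Gamma^A(0,1)$ onto $\Gamma^A(w,\sigma)$, and
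\begin{equation}\label{group}
L_{w,\sigma}L_{w',\sigma'}=L_{w+\sigma w',\sigma\sigma'}.
\end{equation}
To \emph{pass to the frame} $(w,\sigma)$ is to make the change of variables $y=L_{w,\sigma}^Tx$. This replaces each spectrum by its image under $L_{w,\sigma}^{-1}$.

The null vector $N_w=(-2w,|w|^2-1,|w|^2+1)$ satisfies
\begin{equation}\label{normal}
N_w\cdot\xi=a(h+|v-w|^2),\qquad L_{w,\sigma}^TN_{w+\sigma e}=\sigma^2N_e .
\end{equation}
Let $\mathcal E=\{0,e_1,\dots,e_{n-1},-e_1\}\subset\R^{n-1}$. The vectors $N_e$, $e\in\mathcal E$, form a basis of $\R^{n+1}$. By \eqref{normal}, the \emph{plank}
$$P_{w,\sigma}=\{x:|L^T_{w,\sigma}x|\le1\}$$
is thus comparable to the parallelepiped spanned by the null vectors $\pm\sigma^{-2}N_{w+\sigma e}$, $e\in\mathcal E$. For bounded $w$ it has dimensions $1\times\sigma^{-1}\times\dots\times\sigma^{-1}\times\sigma^{-2}$.

Finally, let $\Phi(x)=c(1+|x|)^{-n-2}$ with $\int\Phi=1$, and set
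$$\Phi_{w,\sigma}=|\det L_{w,\sigma}|\,\Phi\circ L_{w,\sigma}^T,\qquad \Phi^K_{w,\sigma}=K^{-n-1}\Phi_{w,\sigma}(\cdot/K),\qquad\Phi^K=\Phi^K_{0,1}.$$
These are even probability densities. If $\psi\in C_c^\infty$, then the kernel of $(\psi\circ L_{w,\sigma}^{-1})(D)$ is $O(\Phi_{w,\sigma})$.

\section{Multiplier and Nikodym estimates}\label{nik}

Local smoothing will be used only through the following two consequences. Both are of a familiar kind, but we include the proofs.

\begin{proposition}\label{mult}
Suppose that $LS(p)$ holds for some $2\le p<\infty$. Let $\chi\in C_c^\infty(\R^n\setminus\{0\})$, $\beta\in C_c^\infty(\R)$ and $R\ge1$, and put
$$m(\xi)=\chi(\uxi)\beta(R(\xi_{n+1}-|\uxi|)).$$
Then $m(D)$ has norm $\lesssim R^\eps$ on $L^p(\ell^2)$ and on $L^{p'}(\ell^2)$.
\end{proposition}

\begin{proposition}\label{plank}
Suppose that $LS(p)$ holds for some $2<p<\infty$, and let $r=(p/2)'$. Then for all $0<\sigma\le1$, $K\ge1$ and $W\ge0$,
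$$\Big\|\sup_{|w|\le A}W*\Phi^K_{w,\sigma}\Big\|_r\lesssim\sigma^{-\eps}\|W\|_r .$$
\end{proposition}

\subsection{Proof of Proposition \ref{mult}}

We have
$$m(D)G(\cdot,t)=\int R^{-1}\check\beta\Big(\frac{t-t'}R\Big)e^{i(t-t')\sqrt{-\Delta}}\chi(D)G(\cdot,t')\,dt'.$$
Let $I_j=[jR,(j+1)R]$. By Minkowski's inequality, \eqref{ls} and H\"older's inequality, the contribution of $t'\in I_k$ has norm in $L^p(\R^n\times I_j)$ at most
$$C(1+|j-k|)^{-2}R^{-1+\frac1p+\eps}\int_{I_k}\|G(\cdot,t')\|_p\,dt'\lesssim(1+|j-k|)^{-2}R^\eps\|G\|_{L^p(\R^n\times I_k)}.$$
Summing gives the bound on $L^p$. The remaining bounds follow from duality and the Marcinkiewicz--Zygmund theorem. \qed

\subsection{Proof of Proposition \ref{plank}}

We first treat tubes around light rays. For $\ell\ge1$, let $\mathcal N_\ell W(x)$ be the supremum over $\omega\in S^{n-1}$ of the average of $W(x+\kappa(\omega,1)+y)$ over $|\kappa|\le\ell$, $|y|\le1$. We claim that
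\begin{equation}\label{ray}
\|\mathcal N_\ell W\|_r\lesssim\ell^\eps\|W\|_r .
\end{equation}
Dilate by $\ell$, and call the resulting operator $\mathcal N$. Tile $\R^n$ by cubes $Q$ of side $\ell$ with centres $x_Q$, and put
$$T_{Q,\omega}=\{(\ux,t):|t|\le2\ell^2,\ |\ux-x_Q-t\omega|\le(n+2)\ell\}.$$
For $\ux\in Q$ we have $\mathcal NW(\ux,0)\lesssim\sup_\omega\ell^{-n-2}\int_{T_{Q,\omega}}W$.

Choose arbitrary directions $\omega_Q$, write $T_Q=T_{Q,\omega_Q}$, and let $c_Q\ge0$ be a finitely supported sequence with $\sum_Q\ell^nc_Q^{p/2}=1$. Let
$$f_Q(\ux)=e^{-i\omega_Q\cdot\ux}\phi\big((\ux-x_Q)/\ell\big),$$
where $\hat\phi\ge0$ is a non-zero bump function supported in a small ball about the origin. Since $|-\omega_Q+\zeta|=1-\omega_Q\cdot\zeta+O(|\zeta|^2)$, we have $|\wave f_Q|\gtrsim1$ on $T_Q$ if this ball is small enough. The $\ell^2$-valued form of \eqref{ls} now gives
$$\Big\|\sum_Qc_Q1_{T_Q}\Big\|_{p/2}\lesssim\ell^{\frac4p+\eps}\Big\|\sum_Qc_Q|f_Q|^2\Big\|_{p/2}\lesssim\ell^{\frac4p+\eps}.$$
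By H\"older's inequality,
$$\sum_Q\ell^nc_Q\cdot\ell^{-n-2}\int_{T_Q}W\lesssim\ell^{-\frac2r+\eps}\|W\|_{L^r(|t|\le2\ell^2)}.$$
Taking the supremum over $c_Q$ and $\omega_Q$, we obtain
$$\|\mathcal NW(\cdot,0)\|_r^r\lesssim\ell^{-2+\eps r}\int_{|t|\le2\ell^2}W^r.$$
Translating this in time and integrating yields \eqref{ray}.

Now we pass to planks. Since $\Phi\lesssim\sum_{j\ge0}2^{-j}2^{-j(n+1)}1_{\{|x|\le2^j\}}$, dilation invariance reduces us to the supremum over $|w|\le A$ of the averages of $W$ on $x+P_{w,\sigma}$. Let $\ell=C\sigma^{-2}$. For $e\in\mathcal E$, let $\mu_e$ be the uniform probability measure on $\{\kappa(\omega,1):|\kappa|\le\ell\}$, where $(\omega,1)$ is parallel to $N_{w+\sigma e}$. The convolution of the $\mu_e$ is the uniform measure on a parallelepiped of volume $O(|P_{w,\sigma}|)$. If $C$ is large, this parallelepiped contains the $(n+1)$-neighbourhood of $P_{w,\sigma}$. Hence, after $n+1$ further averages over the unit ball, the density is still $\gtrsim|P_{w,\sigma}|^{-1}$ on $P_{w,\sigma}$. The average of $W$ on $x+P_{w,\sigma}$ is therefore $O(\mathcal N_\ell^{\,n+1}W(x))$, and we apply \eqref{ray}. \qed

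\section{Weighted estimates}\label{wt}

The sectors $\theta_\omega$ have unit length, so the dual planks have unit thickness. As they point in all directions, there is no scale larger than the wavelength on which all the $|F_\omega|$ are locally constant. We create such a scale by shortening the cone.

Fix $K\ge1$ and $a_0>0$; no constant will depend on them. For $\nu\in K^{-1}\Z^{n-1}$ with $|\nu|\le A+n$, put
$$\Sigma^A=\{\xi\in\Gamma^A(0,1):|a-a_0|\le AK^{-1},\ |h|\le AK^{-2}\},$$
$$\Sigma^A_\nu=\{\xi\in\Sigma^A:|v-\nu|\le AK^{-1}\}.$$
Each non-empty $\Sigma_\nu^A$ lies within $O(K^{-1})$ of a point $\xi_\nu$, and any ball of radius $K^{-1}$ contains $O(1)$ of these points. By \eqref{normal} we also have $|N_\nu\cdot\xi|\lesssim K^{-2}$ on $\Sigma_\nu^A$.

We shall need a smooth projection to $\Sigma^A$. Take cutoffs with values in $[0,1]$ as follows: $\gamma\in C_c^\infty([-1,1]^{n-1})$ with $\sum_{j\in\Z^{n-1}}\gamma(\cdot-j)=1$; $\beta\in C_c^\infty(\R)$ equal to $1$ on $[-A,A]$; and $\beta_1\in C_c^\infty(0,\infty)$ equal to $1$ on $[A^{-1},A]$. Define
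\begin{equation}\label{pi}
\pi_\nu=\beta(K(a-a_0))\cdot\gamma(K(v-\nu))\beta(K^2h)\beta_1(a),\qquad\Pi=\sum_\nu\pi_\nu(D).
\end{equation}
Then $\Pi$ is a self-adjoint contraction on $L^2$ whose symbol is $1$ on $\Sigma^A$, and $\pi_\nu$ is supported in $\Sigma_\nu^{A'}$ for some $A'$ depending on $A$ and $n$.

Our first estimate says that a function with spectrum in $\Sigma^A$ cannot concentrate on a set which is thin at scale $K$.

\begin{proposition}\label{thin}
Let $Y\subset\R^{n+1}$ satisfy $|Y\cap Q|\le\lambda|Q|$ for every cube $Q$ of side $K$. If $F\in L^2$ has spectrum in $\Sigma^A$, then
$$\int_Y|F|^2\lesssim K^\eps\lambda^{\frac2{n+1}}\int|F|^2 .$$
\end{proposition}

This is a form of the refined decoupling inequality of Guth, Iosevich, Ou and Wang \cite{giow}. For strictly convex hypersurfaces it is contained in the work of Carbery, Iliopoulou and Wang \cite{ciw}, and refined decoupling for the cone in $\R^3$ appears in \cite{ggghmw}. We give a direct proof along the lines of these papers.

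The next result is the heart of the paper.

\begin{theorem}\label{dual}
Let $0<s<1$ and $B\ge1$. Let $U$ be a bounded positive function on $\R^{n+1}$ such that
\begin{equation}\label{a1}
U*\Phi^K\le BU,\qquad U*\Phi_{\nu,1/K}\le BU\quad\text{for all }\nu .
\end{equation}
If $F_\nu\in L^2$ has spectrum in $\Sigma_\nu^A$, and $V\in L^2$ has spectrum in $\Sigma^A$, then
$$\Big|\Big\langle\sum_\nu F_\nu,V\Big\rangle\Big|\lesssim K^\eps B^{\frac{n+2}{1-s}}\Big(\sum_\nu\int|F_\nu|^2U^s\Big)^{1/2}\Big(\int|V|^2U^{-s}\Big)^{1/2}.$$
\end{theorem}

If $U$ were constant on cubes of side $K$, this would be a consequence of Cauchy--Schwarz and local orthogonality. The point is that $U$ may vary at the unit scale. Neither result uses local smoothing.

\subsection{Proof of Proposition \ref{thin}}

Let $q=\frac{2(n+1)}{n-1}$. We begin with a weighted form of Theorem \ref{bd}.

\begin{lemma}\label{wdec}
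Let $H\ge1$, and let $\mu$ range over a non-empty subset of $H^{-1}\Z^{n-1}\cap[0,1)^{n-1}$. Suppose that $G_\mu\in L^2$ has spectrum in $\Gamma^A(\mu,1/H)$, and that $g_\mu>0$ obeys
$$g_\mu(x+y)\le A(1+H^{-2}|y|)^{n+2}g_\mu(x).$$
Then
$$\int\Big|\sum_\mu G_\mu\Big|^q\Big(\sum_\mu g_\mu\Big)^{1-\frac q2}\lesssim H^\eps\sum_\mu\int|G_\mu|^qg_\mu^{1-\frac q2}.$$
\end{lemma}

\begin{proof}
Tile $\R^{n+1}$ by cubes $Q$ of side $H^2$ with centres $x_Q$. Let $\phi_Q=\phi(H^{-2}(\cdot-x_Q))$, where $\phi$ is a Schwartz function with $|\phi|\ge1$ on the unit cube. If the spectrum of $\phi$ is small enough, then $\phi_QG_\mu$ has spectrum in $\Gamma^{2A}(\mu,1/H)$. By Theorem \ref{bd} and H\"older's inequality,
\begin{align*}
\int_Q\Big|\sum_\mu G_\mu\Big|^q&\lesssim H^\eps\Big(\sum_\mu\|\phi_QG_\mu\|_q^2\Big)^{q/2}\\
&\le H^\eps\Big(\sum_\mu g_\mu(x_Q)\Big)^{\frac q2-1}\sum_\mu g_\mu(x_Q)^{1-\frac q2}\|\phi_QG_\mu\|_q^q .
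\end{align*}
On $Q$ we have $g_\mu\sim g_\mu(x_Q)$. Moreover $\sum_Qg_\mu(x_Q)^{1-q/2}|\phi_Q|^q\lesssim g_\mu^{1-q/2}$, by the rapid decay of $\phi$. The lemma follows on summing in $Q$.
\end{proof}

Fix a large integer $N$. After replacing $K$ by a comparable number and enlarging $A$ and $\lambda$ by bounded factors, we may assume that $K=H^N$ for an integer $H\ge2$. Put $F_\nu=\pi_\nu(D)F$, discarding those that vanish identically. Then $F=\sum F_\nu$ and $\sum\|F_\nu\|_2^2\le\|F\|_2^2$. Define
$$|x|_\nu=K^{-1}\dist(x,\R N_\nu)+K^{-2}|x|,\qquad g_\nu=|F_\nu|^2*\Psi_\nu,$$
where $\Psi_\nu$ is the multiple of $(1+H^{-2}|x|_\nu)^{-n-2}$ with integral $1$. We record three properties of $g_\nu$.

First, the spectrum of $F_\nu$ lies in a box dual to the tube $\{|x|_\nu\le1\}$. So $F_\nu$ is reproduced by a kernel which has $L^1$ norm $O(1)$ and is $O(H^{2(n+1)}\Psi_\nu)$. By Cauchy--Schwarz,
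\begin{equation}\label{g1}
|F_\nu|^2\lesssim H^{2(n+1)}g_\nu .
\end{equation}
Second, $\Psi_\nu$ is comparable to a constant on each cube of side $K$. Hence $1_Y*\Psi_\nu\lesssim\lambda$, and
\begin{equation}\label{g2}
\int_Yg_\nu\lesssim\lambda\|F_\nu\|_2^2 .
\end{equation}
Third, suppose that $K^{-1}\le\sigma\le1$ and $|w-\nu|\lesssim\sigma$. The vectors $\sigma^{-2}N_{w+\sigma e}$, $e\in\mathcal E$, have length $O(K^2)$ and lie within $O(K)$ of the line $\R N_\nu$. Thus $|y|_\nu\lesssim|L_{w,\sigma}^Ty|$, and
\begin{equation}\label{g3}
g_\nu(x+y)\lesssim(1+H^{-2}|L_{w,\sigma}^Ty|)^{n+2}g_\nu(x).
\end{equation}

For a cube $\tau=w+[0,\sigma)^{n-1}$ with $\sigma=H^{-j}$, $0\le j\le N$ and $w\in\sigma\Z^{n-1}$, put $F_\tau=\sum_{\nu\in\tau}F_\nu$ and $g_\tau=\sum_{\nu\in\tau}g_\nu$. We ignore cubes containing no $\nu$. If $j<N$, pass to the frame $(w,\sigma)$. By \eqref{g3}, Lemma \ref{wdec} applies to the subcubes $\tau'$ of $\tau$ of side $\sigma/H$, and gives
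$$\int|F_\tau|^qg_\tau^{1-\frac q2}\lesssim H^\eps\sum_{\tau'}\int|F_{\tau'}|^qg_{\tau'}^{1-\frac q2}.$$
There are $O(1)$ cubes of side $1$. Writing $g=\sum g_\nu$, iterating $N$ times and using \eqref{g1}, we find that
$$\int|F|^qg^{1-\frac q2}\le C_{N,\eps}K^\eps\sum_\nu\int|F_\nu|^qg_\nu^{1-\frac q2}\le C'_{N,\eps}K^{\eps+C_n/N}\|F\|_2^2 .$$
Since $1-\frac2q=\frac2{n+1}$, H\"older's inequality gives
$$\int_Y|F|^2\le\Big(\int|F|^qg^{1-\frac q2}\Big)^{\frac2q}\Big(\int_Yg\Big)^{\frac2{n+1}}.$$
The proposition now follows from \eqref{g2} on taking $N$ large. \qed

\subsection{Proof of Theorem \ref{dual}}

Let $F=\sum F_\nu$. The idea is to replace $F$ by a function which has the same pairing with $V$, but which vanishes where $U$ is much larger than its average at scale $K$. We construct it by a Neumann series, as in the recovery of band-limited functions from incomplete data \cite{ds}. Proposition \ref{thin} makes the series converge in $L^2$, and the condition $s<1$ leaves room to carry this over to the weighted space.

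Put $\bar U=U*\Phi^K$. Then $\bar U$ and $\bar U^s$ are $K$-regular in the sense of the Appendix. By \eqref{a1}, and because convolutions commute,
\begin{equation}\label{ubar}
\bar U\le BU,\qquad\bar U*\Phi_{\nu,1/K}\le B\bar U .
\end{equation}
Let $\Lambda\ge1$ be a number to be chosen later, and set
$$Y=\{U>\Lambda\bar U\},\qquad TG=\Pi(1_YG).$$
We estimate $T$ on two spaces.

At every point of a cube $Q$ of side $K$ we have $\bar U\gtrsim|Q|^{-1}\int_QU$. So $|Y\cap Q|\lesssim\Lambda^{-1}|Q|$ by Chebyshev's inequality. Applying Proposition \ref{thin} (with $A'$ in place of $A$) to the adjoint $1_Y\Pi$, we get
\begin{equation}\label{t0}
\|T\|_{L^2\to L^2}\lesssim K^\eps\Lambda^{-\frac1{n+1}} .
\end{equation}

Next we claim that, whatever the value of $\Lambda$,
\begin{equation}\label{t1}
\|T\|_{L^2(\bar U)\to L^2(\bar U)}\lesssim B^{1/2}.
\end{equation}
The factor $1_Y$ is a contraction, so we need only consider $\Pi$. The first factor of $\pi_\nu$ in \eqref{pi} acts by convolution along a line with a Schwartz density at scale $K$. This is bounded on $L^2(\bar U)$ by Lemma \ref{orth}(i). The product of the other factors has the form $\psi\circ L_{\nu,1/K}^{-1}$ for a fixed $\psi\in C_c^\infty$, so its kernel is $O(\Phi_{\nu,1/K})$. By \eqref{ubar} and Lemma \ref{conv}, $\pi_\nu(D)$ therefore has norm $O(B^{1/2})$ on $L^2(\bar U)$. Choose $\varphi\in C_c^\infty$ so that $\varphi_\nu=\varphi(K(\cdot-\xi_\nu))$ equals $1$ on the support of $\pi_\nu$. By parts (ii) and (iii) of Lemma \ref{orth},
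$$\int|\Pi G|^2\bar U\lesssim\sum_\nu\int|\pi_\nu(D)\varphi_\nu(D)G|^2\bar U\lesssim B\sum_\nu\int|\varphi_\nu(D)G|^2\bar U\lesssim B\int|G|^2\bar U,$$
which proves \eqref{t1}.

Interpolation with change of measure \cite{sw} between \eqref{t0} and \eqref{t1} gives
$$\|T\|_{L^2(\bar U^s)\to L^2(\bar U^s)}\lesssim B^{s/2}\big(K^\eps\Lambda^{-\frac1{n+1}}\big)^{1-s}.$$
We now take $\Lambda=C(K^\eps B^{1/(1-s)})^{n+1}$, with $C$ so large that $T$ has norm at most $\frac12$ on both $L^2$ and $L^2(\bar U^s)$. Then $\tilde F=\sum_{j\ge0}T^jF$ converges in both spaces, and
$$F=\tilde F-\Pi(1_Y\tilde F),\qquad\|\tilde F\|_{L^2(\bar U^s)}\le2\|F\|_{L^2(\bar U^s)}.$$
Since $\Pi$ is self-adjoint and $\Pi V=V$, we have
$$\langle F,V\rangle=\langle\tilde F,V\rangle-\langle1_Y\tilde F,V\rangle=\langle1_{Y^c}\tilde F,V\rangle .$$
Outside $Y$ we have $U^s\le\Lambda^s\bar U^s$. By Lemma \ref{orth}(ii) and \eqref{ubar},
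$$\int_{Y^c}|\tilde F|^2U^s\le4\Lambda^s\int|F|^2\bar U^s\lesssim\Lambda^s\sum_\nu\int|F_\nu|^2\bar U^s\le(\Lambda B)^s\sum_\nu\int|F_\nu|^2U^s .$$
The theorem follows from Cauchy--Schwarz, after renaming $\eps$. \qed

\subsection{Proof of Theorem \ref{main}}\label{proof}

Theorem \ref{dual} passes from one angular scale to another which is $K$ times finer. We shall apply it a bounded number of times, with $K$ a small power of $\delta^{-1}$. The cone has to be shortened only once, at a cost of $O(K)$. At each step, all the sectors will be handled by a single multiplier and a single weight.

\emph{Step 1. Reductions.} The case $p=2$ is Plancherel's theorem. We claim that it suffices to prove \eqref{sf} for Schwartz functions and for $2<p<p_0$. Indeed, assume this, let $2<p_1\le p_0$, and take $2<p<p_1$. Tile $\R^{n+1}$ by cubes $Q$ of side $\delta^{-2}$, and let $\phi_Q$ be as in the proof of Lemma \ref{wdec} with $H=\delta^{-1}$. If $F_\omega\in L^{p_1}$, then $\phi_QF_\omega$ is a Schwartz function with spectrum in a slightly larger sector. Write $F=\sum F_\omega$ and $S=(\sum|F_\omega|^2)^{1/2}$. By the inequalities of Bernstein and H\"older,
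$$\|F\|_{L^{p_1}(Q)}\lesssim\|\phi_QF\|_p\lessapprox\|\phi_QS\|_p\lesssim\delta^{-2(n+1)(\frac1p-\frac1{p_1})}\big\||\phi_Q|^{1/2}S\big\|_{p_1}.$$
Summing in $\ell^{p_1}$ over $Q$, and taking $p$ close to $p_1$, we obtain $SF(p_1)$.

Fix $2<p<p_0$ and Schwartz functions $F_\omega$. By splitting $\Omega$ into $O(1)$ parts and rotating, we may assume that $\omega_n\ge\frac12$ on $\Omega$. Let $M$ be a large integer, on which constants may now depend, and put $K=\lfloor\delta^{-1/M}\rfloor$. We may assume that $\delta$ is small. It suffices to prove \eqref{sf} with an extra factor of $K$, since $M$ is arbitrary.

Use a smooth partition of unity in the variable $a$, at scale $K^{-1}$, to split each $F_\omega$ into $O(K)$ pieces. Each cutoff acts by convolution with a measure of mass $O(1)$ which does not depend on $\omega$, and so increases $\|S\|_p$ by at most a constant factor. It therefore suffices to prove \eqref{sf} when all the spectra lie in a slab $|a-a_0|\le K^{-1}$.

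For $\sigma=K^{-j}$, $0\le j\le M$, consider the cubes $\tau=w_\tau+[0,\sigma)^{n-1}$ with $w_\tau\in\sigma\Z^{n-1}$. We keep only those which contain some $w(\omega)$. Put
$$F_\tau=\sum_{w(\omega)\in\tau}F_\omega,\qquad S_\sigma=\Big(\sum_{\tau\text{ of side }\sigma}|F_\tau|^2\Big)^{1/2}.$$
There are $O(1)$ cubes of side $1$, so $|F|\lesssim S_1$. Since $K^{-M}\sim\delta$, we have $S_{K^{-M}}\lesssim S$. We are thus reduced to showing that
\begin{equation}\label{step}
\|S_\sigma\|_p\lessapprox\|S_{\sigma/K}\|_p
\end{equation}
for $\sigma=K^{-j}$, $0\le j<M$. Note that $\sigma/K\ge\delta$. From now on $\tau$ denotes a cube of side $\sigma$, and $\tau'$ a cube of side $\sigma/K$.

\emph{Step 2. Dualization.} Let $R=(K/\sigma)^2\le\delta^{-2}$, and set
$$m(\xi)=\chi(\uxi)\,\beta(R(\xi_{n+1}-|\uxi|))\,\beta(K(a-a_0)).$$
Here $\beta$ is as in \eqref{pi}, and $\chi\in C_c^\infty(\R^n\setminus\{0\})$ is real and equals $1$ for $A^{-1}\le|\uxi|\le A$. Then $m=1$ on the spectrum of every $F_\omega$. There is a constant $A_1$ such that $F_\tau$ has spectrum in $\Gamma^{A_1}(w_\tau,\sigma)$. Choose a real $\psi\in C_c^\infty(\{a>0\})$ equal to $1$ on $\Gamma^{A_1}(0,1)$, and put
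$$G_\tau=F_\tau S_\sigma^{p-2},\qquad E_\tau=m(D)G_\tau,\qquad V_\tau=(\psi\circ L_{w_\tau,\sigma}^{-1})(D)E_\tau .$$
These functions are bounded and rapidly decreasing, and
\begin{equation}\label{pair}
\|S_\sigma\|_p^p=\sum_\tau\langle F_\tau,G_\tau\rangle=\sum_\tau\langle F_\tau,V_\tau\rangle .
\end{equation}
Let $E=(\sum_\tau|E_\tau|^2)^{1/2}$; we may assume that $E$ is not identically zero. The symbol $m$ is the same for all $\tau$, and its last factor acts by convolution with a measure of mass $O(1)$. Since $LS(p)$ holds, Proposition \ref{mult} gives
\begin{equation}\label{E}
\|E\|_{p'}\lessapprox\Big\|\Big(\sum_\tau|G_\tau|^2\Big)^{1/2}\Big\|_{p'}=\|S_\sigma\|_p^{p-1}.
\end{equation}

\emph{Step 3. The weight.} Let $r=(p/2)'$, $r_0=(p_0/2)'$ and $s=r_0/r$. Then $0<s<1$, because $p<p_0$. Note that $(2-p')r=p'$. Define
$$\mathcal MW=\sup_{|w|\le A_2}\max\big(W*\Phi_{w,\sigma},\ W*\Phi^K_{w,\sigma},\ W*\Phi_{w,\sigma/K}\big),$$
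where $A_2$ is a large constant. By Proposition \ref{plank} at the exponent $p_0$, this operator has norm $\lessapprox1$ on $L^{r_0}$. Apply Lemma \ref{rdf} to $W=E^{(2-p')/s}$. We obtain a bounded positive function $U$ and a number $1\le B\lessapprox1$ such that
\begin{equation}\label{U}
U^s\ge E^{2-p'},\qquad\|U^s\|_r\le2\|E\|_{p'}^{2-p'},\qquad\mathcal MU\le BU .
\end{equation}

\emph{Step 4. Conclusion.} Fix $\tau$ and pass to the frame $(w_\tau,\sigma)$. The subcubes $\tau'\subset\tau$ have corners $w_\tau+\sigma\nu$, with $\nu\in K^{-1}\Z^{n-1}\cap[0,1)^{n-1}$. In this frame $F_{\tau'}$ has spectrum in $\Sigma_\nu^{A'}$, for some constant $A'$.

Likewise $V_\tau$ has spectrum in $\Sigma^{A'}$. Indeed, the factor $\psi$ makes $v$, $a$ and $a^{-1}$ bounded. The factor $m$ then gives $|a-a_0|\lesssim K^{-1}$ and $|h|\lesssim\sigma^{-2}R^{-1}=K^{-2}$.

By \eqref{group}, the densities $\Phi^K_{w_\tau,\sigma}$ and $\Phi_{w_\tau+\sigma\nu,\sigma/K}$ become $\Phi^K$ and $\Phi_{\nu,1/K}$ in this frame. So \eqref{U} implies \eqref{a1} if $A_2$ is large enough. We may therefore apply Theorem \ref{dual}. Its conclusion is unaffected by linear changes of variables, so in the original coordinates
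$$|\langle F_\tau,V_\tau\rangle|\lessapprox\Big(\sum_{\tau'\subset\tau}\int|F_{\tau'}|^2U^s\Big)^{1/2}\Big(\int|V_\tau|^2U^{-s}\Big)^{1/2}.$$
The multiplier which takes $E_\tau$ to $V_\tau$ has kernel $O(\Phi_{w_\tau,\sigma})$. By \eqref{U} and Lemma \ref{conv},
$$\sum_\tau\int|V_\tau|^2U^{-s}\lesssim B\int E^2U^{-s}\lessapprox\|E\|_{p'}^{p'} .$$
By H\"older's inequality and \eqref{U},
$$\sum_{\tau'}\int|F_{\tau'}|^2U^s\le\|S_{\sigma/K}\|_p^2\|U^s\|_r\lesssim\|S_{\sigma/K}\|_p^2\|E\|_{p'}^{2-p'} .$$
Inserting these three estimates into \eqref{pair}, and using Cauchy--Schwarz and \eqref{E}, we obtain
$$\|S_\sigma\|_p^p\lessapprox\|S_{\sigma/K}\|_p\|E\|_{p'}\lessapprox\|S_{\sigma/K}\|_p\|S_\sigma\|_p^{p-1}.$$
Since $\|S_\sigma\|_p$ is finite, this is \eqref{step}. \qed

\section{Applications}\label{app}

Throughout this section we assume Theorem \ref{oa}. Our first application is a Littlewood--Paley theorem for the sectors of the cone. It shows that the cone multiplier estimate survives when the sectors are given arbitrary bounded coefficients.

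\begin{theorem}\label{lp}
Let $\frac{2n}{n+1}\le p\le\frac{2n}{n-1}$ and $\psi\in C_c^\infty(\{a>0\})$. For $w\in\delta\Z^{n-1}$ with $|w|\le A$, put $\psi_w=\psi\circ L_{w,\delta}^{-1}$. Then $SF(p)$ holds, and
\begin{align}
\Big\|\Big(\sum_w|\psi_w(D)G|^2\Big)^{1/2}\Big\|_p&\lessapprox\|G\|_p,\label{fwd}\\
\Big\|\sum_wc_w\psi_w(D)G\Big\|_p&\lessapprox\sup_w|c_w|\,\|G\|_p\label{unc}
\end{align}
for all $G\in L^p$ and all complex numbers $c_w$.
\end{theorem}

\begin{proof}
The case $p=2$ is Plancherel's theorem. We next prove \eqref{fwd} for $2<p\le p_n$ and Schwartz $G$. Enlarge $A$ so that $\psi$ is supported in $\Gamma^A(0,1)$. Take $M$ and $K$ as in Section \ref{proof}, together with the cubes $\tau$ of sides $1,K^{-1},\dots,K^{-M}$ which contain some $w$. At a cost of $O(K)$, we may assume that $G$ has spectrum in a slab $|a-a_0|\le K^{-1}$ contained in $\{(2A)^{-1}\le a\le2A\}$.

Let $\tilde\psi\in C_c^\infty(\{a>0\})$ equal $1$ on $\Gamma^{2A+n}(0,1)$. For $\tau$ of side $\sigma$, put $\tilde\psi_\tau=\tilde\psi\circ L_{w_\tau,\sigma}^{-1}$ and $G_\tau=\tilde\psi_\tau(D)G$. If $\delta$ is small, then $G_{\tau'}=\tilde\psi_{\tau'}(D)G_\tau$ whenever $\tau'\subset\tau$ has side $\sigma/K$. Similarly $\psi_w(D)G=\psi_w(D)G_\tau$ whenever $w\in\tau$.

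Let $W\ge0$ be bounded, with $\|W\|_r=1$, where $r=(p/2)'$. Apply Lemma \ref{rdf} to the supremum of the convolutions with $\Phi_{w',\sigma}$ and $\Phi^K_{w',\sigma}$, where $|w'|\lesssim1$ and $\sigma\in\{1,K^{-1},\dots,K^{-M},\delta\}$. By Proposition \ref{plank}, we get $U\ge W$ with $\|U\|_r\le2$ such that each of these convolutions of $U$ is at most $BU$, where $B\lessapprox1$.

Pass to the frame of $\tau$. The spectrum of $G_{\tau'}$ lies in some $\Sigma_\nu^{A'}$, so for a suitable $\varphi$ we have $G_{\tau'}=\tilde\psi_{\tau'}(D)\varphi_\nu(D)^2G_\tau$. The kernels of $\tilde\psi_{\tau'}(D)$ and $\varphi_\nu(D)$ are $O(\Phi_{\nu,1/K})$ and $O(\Phi^K)$ respectively. Writing $\bar U=U*\Phi^K$, we have by Lemmas \ref{conv} and \ref{orth}(iii)
$$\sum_{\tau'\subset\tau}\int|G_{\tau'}|^2U\lesssim B\sum_\nu\int|\varphi_\nu(D)G_\tau|^2\bar U\lesssim B\int|G_\tau|^2\bar U\le B^2\int|G_\tau|^2U .$$
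We iterate this $M$ times. There are $O(1)$ cubes of side $1$, and $O(1)$ points $w$ in each cube of side $K^{-M}$; at these two ends we simply use Lemma \ref{conv}. This gives
$$\sum_w\int|\psi_w(D)G|^2W\lessapprox\int|G|^2U\lesssim\|G\|_p^2 .$$
Taking the supremum over $W$, and $M$ large, proves \eqref{fwd}.

For $2<p\le p_n$, \eqref{unc} follows from \eqref{fwd} and Corollary \ref{full}. For $p<2$ it follows by duality, and then Khintchine's inequality gives \eqref{fwd} for $p<2$. Finally, let $p<2$. After the usual splitting and rotation, we may write $\sum F_\omega=\sum_w\psi_w(D)F_w$ for a suitable real $\psi$, where each $F_w$ is a sum of $O(1)$ of the $F_\omega$. Thus $SF(p)$ follows from the dual of \eqref{fwd} at the exponent $p'$.
\end{proof}

Our second application is a form of local smoothing in which the data is measured by its angular square function. The right-hand side below does not see constructive interference between different directions at time zero.

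\begin{corollary}
Let $2\le p\le p_n$, and let $\Omega\subset S^{n-1}$ be $\delta$-separated. Suppose that $f_\omega\in L^p(\R^n)$ has spectrum in $\{1\le|\uxi|\le2,\ |\uxi/|\uxi|-\omega|\le\delta\}$. Then
$$\Big\|\wave\sum_\omega f_\omega\Big\|_{L^p(\R^n\times[-\delta^{-2},\delta^{-2}])}\lessapprox\delta^{-2/p}\Big\|\Big(\sum_\omega|f_\omega|^2\Big)^{1/2}\Big\|_p .$$
\end{corollary}

\begin{proof}
Let $\phi$ be a Schwartz function on $\R$ with compact spectrum and with $|\phi|\ge1$ on $[-1,1]$. Apply Corollary \ref{full} to $F_\omega=\phi(\delta^2t)\wave f_\omega$. Then estimate the square function on each region $|t|\le2^j\delta^{-2}$ by the $\ell^2$-valued form of \eqref{ls}, and sum in $j\ge0$ using the decay of $\phi$.
\end{proof}

\section{Further remarks}

The proof of Theorem \ref{main} treats the two sides of the pairing \eqref{pair} quite differently. Theorem \ref{dual} is in effect a \emph{lower} bound for the weighted norm of $V$, and for this decoupling is enough. The corresponding \emph{upper} bound is needed only once in each step, in \eqref{E}, and there it carries no weight. This is why an unweighted black box suffices. In particular, any proof of the conclusions of Propositions \ref{mult} and \ref{plank} gives a proof of the square function estimate.

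We have not quantified the loss $\delta^{-\eps}$. The argument incurs it in Theorem \ref{bd}, in shortening the cone, and in passing to the endpoint $p=p_0$. We have also treated only the circular cone. Step 2 of Section \ref{proof} uses one multiplier for all the sectors, so local smoothing for the circular cone does not by itself give the result for other positively curved cones.

\section{Appendix: Some elementary facts about weights}

We gather here three standard lemmas which were used above.

\begin{lemma}\label{conv}
Let $\mu$ be an even probability measure, let $k$ be a complex measure with $|k|\le C\mu$, and let $u>0$. Then
$$\int|k*G|^2u\le C^2\int|G|^2(u*\mu).$$
If moreover $u*\mu\le Bu$ with $B\ge1$, then $\int|k*G|^2u^s\le C^2B\int|G|^2u^s$ for $-1\le s\le1$.
\end{lemma}

\begin{proof}
The first claim follows from $|k*G|^2\le C^2\mu*|G|^2$. For $0\le s\le1$ the second follows from the first, since $u^s*\mu\le(u*\mu)^s$ by Jensen's inequality. The case $s<0$ follows by duality.
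\end{proof}

We call $u>0$ \emph{$K$-regular} if $u(x+y)\le(1+|y|/K)^{n+2}u(x)$ for all $x,y$. If $U$ is bounded and positive, then $U*\Phi^K$ is $K$-regular. If $u$ is $K$-regular, then so is $u^s$ for $|s|\le1$.

\begin{lemma}\label{orth}
Let $u$ be $K$-regular. Let $\xi_\nu$ be finitely many points, at most $A$ of which lie in any ball of radius $K^{-1}$.
\begin{enumerate}
\item[(i)] If $\int(1+|y|/K)^{n+2}\,d|k|(y)\le A$, then convolution with $k$ has norm $O(1)$ on $L^2(u)$.
\item[(ii)] If $G_\nu$ has spectrum within $AK^{-1}$ of $\xi_\nu$, then $\int|\sum G_\nu|^2u\lesssim\sum\int|G_\nu|^2u$.
\item[(iii)] If $\varphi\in C_c^\infty$ and $\varphi_\nu=\varphi(K(\cdot-\xi_\nu))$, then $\sum\int|\varphi_\nu(D)G|^2u\lesssim\int|G|^2u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Minkowski's inequality. For (ii), tile space by cubes $Q$ of side $K$ with centres $x_Q$. Take Schwartz functions $\phi_Q$ adapted to them, with $|\phi_Q|\ge1$ on $Q$ and with spectrum within $K^{-1}$ of the origin. Then $u\sim\sum_Qu(x_Q)|\phi_Q|^2$. For each $Q$ the spectra of the $\phi_QG_\nu$ have bounded overlap, so Plancherel's theorem applies. The dual of (iii) is the estimate
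$$\int\Big|\sum_\nu\overline{\varphi_\nu}(D)G_\nu\Big|^2u^{-1}\lesssim\sum_\nu\int|G_\nu|^2u^{-1},$$
which follows from (ii) and (i) applied to $u^{-1}$.
\end{proof}

The last lemma is the construction of Rubio de Francia \cite{rdf}.

\begin{lemma}\label{rdf}
Let $\mathcal M$ be a supremum of convolutions with strictly positive probability densities, with norm at most $B_0$ on $L^r$, where $B_0\ge1$. Let $W\ge0$ be a non-zero bounded function in $L^r$. Then there is a bounded positive function $U\ge W$ with $\|U\|_r\le2\|W\|_r$ and $\mathcal MU\le2B_0U$.
\end{lemma}

\begin{proof}
Take $U=\sum_{j\ge0}(2B_0)^{-j}\mathcal M^jW$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bourgain}
J. Bourgain, \emph{Estimates for cone multipliers}, Oper. Theory Adv. Appl. \textbf{77} (1995), 41--60.

\bibitem{bd}
J. Bourgain, C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. \textbf{182} (2015), 351--389.

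\bibitem{ciw}
A. Carbery, M. Iliopoulou, H. Wang, \emph{Some sharp inequalities of Mizohata--Takeuchi-type}, Rev. Mat. Iberoam. \textbf{40} (2024), 1387--1418.

\bibitem{ds}
D. Donoho, P. Stark, \emph{Uncertainty principles and signal recovery}, SIAM J. Appl. Math. \textbf{49} (1989), 906--931.

\bibitem{ggghmw}
S. Gan, S. Guo, L. Guth, T. Harris, D. Maldague, H. Wang, \emph{On restricted projections to planes in $\R^3$}, arXiv:2207.13844.

\bibitem{giow}
L. Guth, A. Iosevich, Y. Ou, H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020), 779--830.

\bibitem{gwz}
L. Guth, H. Wang, R. Zhang, \emph{A sharp square function estimate for the cone in $\R^3$}, Ann. of Math. \textbf{192} (2020), 551--581.

\bibitem{lv}
S. Lee, A. Vargas, \emph{On the cone multiplier in $\R^3$}, J. Funct. Anal. \textbf{263} (2012), 925--940.

\bibitem{mock}
G. Mockenhaupt, \emph{A note on the cone multiplier}, Proc. Amer. Math. Soc. \textbf{117} (1993), 145--152.

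\bibitem{mss}
G. Mockenhaupt, A. Seeger, C. Sogge, \emph{Wave front sets, local smoothing and Bourgain's circular maximal theorem}, Ann. of Math. \textbf{136} (1992), 207--218.

\bibitem{openai}
OpenAI, \emph{Local smoothing for the Euclidean wave equation}, preprint, 25 October 2026.

\bibitem{ps}
M. Pramanik, A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. \textbf{129} (2007), 61--103.

\bibitem{rdf}
J.~L. Rubio de Francia, \emph{Factorization theory and $A_p$ weights}, Amer. J. Math. \textbf{106} (1984), 533--547.

\bibitem{sogge}
C. Sogge, \emph{Propagation of singularities and maximal functions in the plane}, Invent. Math. \textbf{104} (1991), 349--376.

\bibitem{sw}
E.~M. Stein, G. Weiss, \emph{Interpolation of operators with change of measures}, Trans. Amer. Math. Soc. \textbf{87} (1958), 159--172.

\bibitem{tao}
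T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. \textbf{96} (1999), 363--375.

\bibitem{tv}
T. Tao, A. Vargas, \emph{A bilinear approach to cone multipliers II. Applications}, Geom. Funct. Anal. \textbf{10} (2000), 216--258.

\bibitem{tvv}
T. Tao, A. Vargas, L. Vega, \emph{A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. \textbf{11} (1998), 967--1000.

\bibitem{wang}
X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective}, arXiv:2611.30274.

\end{thebibliography}
\end{document}
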